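\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newcommand{\eps}{\epsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\E}{\operatorname{\bf E}}
\newcommand{\BF}{\mathbf{BF}}
\newcommand{\MST}{\mathbf{MST}}
\newcommand{\OPT}{\mathbf{OPT}}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}

\title{Streaming Matching and Steiner Forest to a Constant Factor,\\ and MST in Optimally Few Passes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the cost of geometric network design problems on a stream of insertions and deletions of $n$ points in high-dimensional $\ell_1$ or $\ell_2$ space. For the minimum spanning tree (MST), a constant approximation in $n^{\eps}$ space is known [Chen, Cohen-Addad, Jayaram, Levi, Waingarten, STOC~'23]. For minimum-weight perfect matching and Steiner forest, the approximation known in such space is polylogarithmic. We give a one-pass $O(c)$-approximation in $n^{O(1/c)}$ space for every problem that asks for the cheapest forest whose trees have total charge zero. This class contains matching, Steiner forest with demand pairs, point-to-point connection and MST. In $\ell_1$, we prove that the trade-off is optimal for matching, even without deletions.

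We also determine how many passes are needed for a $(1+\eps)$-approximation to MST. With $O(1/\eps)$ passes, $\poly(d,\log n,1/\eps)$ space suffices in dimension $d$; earlier constant-pass algorithms used polynomial space. With $3\le\alpha\ll1/\eps$ passes, the space complexity is $n^{1-\Theta(\alpha\eps)}$.
\end{abstract}

\section{Introduction}

Spanning trees, perfect matchings and Steiner forests are basic objects of network design. Offline they can be treated together: the primal-dual method of Agrawal, Klein and Ravi~\cite{AKR} and Goemans and Williamson~\cite{GW} approximates all of them within a factor of two.

Much less is known in Indyk's geometric streaming model~\cite{Ind}. Here points of $[\Lambda]^d$ are inserted and deleted, at most $n$ remain at the end, and the algorithm must estimate the optimal cost in small space. MST and minimum-weight matching were two of the problems with which the model was introduced. Random tree embeddings approximate both, and Steiner forest as well, within $O(\log n\log(d\Lambda))$ in high dimension~\cite{Ind,AIK}.

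For MST this was improved to $\tilde O(\log n)$ in~\cite{CJLW}. Chen, Cohen-Addad, Jayaram, Levi and Waingarten~\cite{CCJLW} then obtained an $\tilde O(\delta^{-2})$-approximation in one pass and $n^{O(\delta)}$ space for $\ell_2$. In the same space, they obtained a $(1+\eps)$-approximation with $\tilde O(1/(\delta\eps))$ passes. Their algorithms count connected components of threshold graphs, following~\cite{CRT,CS}. Such counts do not give the cost of a matching, which can be far smaller than the MST and depends on cancellations between points. Their number of passes also grows without bound as the space becomes subpolynomial. We address two questions.

\begin{quote}\it
{\bf (1)} Is a one-pass constant approximation particular to MST, or does it extend to matching, Steiner forest and their relatives?

{\bf (2)} How many passes does a $(1+\eps)$-approximation to MST require, and is polynomial space needed at all?
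\end{quote}
The first half of Question (2) is one of the two questions posed in~\cite{CCJLW}.

\subsection{Our Results}

Fix a prime $q$ and an integer $M$. A \emph{charge vector} $x$ assigns an element of $\F_q^M$ to each point of $[\Lambda]^d$. An update adds $\pm1$ to one coordinate of the charge of one point. At the end of the stream the charges sum to zero, and at most $n$ points, the \emph{terminals}, have nonzero charge. A \emph{balanced forest} is a spanning forest on the terminals in which every tree has total charge zero. We write $\BF(x)$ for the minimum length of one, and put $L=\log_2(2n\Lambda qM)$. The following are special cases.
\begin{itemize}
\item \emph{Minimum-weight perfect matching.} Give every point the charge $1\in\F_2$. The vertices of an even tree can be paired by edge-disjoint paths, so $\BF(x)$ is the matching cost.
\item \emph{Steiner forest.} Give both endpoints of the $j$-th demand pair the charge $e_j\in\F_2^M$. They may arrive separately. Steiner points change the optimum by a factor of at most two.
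\item \emph{Point-to-point connection.} Take $q>n$, and charges $+1$ for sources and $-1$ for destinations.
\item \emph{MST.} Take $q=2$, give each point $u\in P$ the charge $e_u$, and add $\sum_{u\in P}e_u$ to one point of $P$. This last update can be made after the stream ends (Section~\ref{sec:sketch}).
\end{itemize}
Our main result handles all of them with one sketch.

\begin{theorem}\label{thm:main}
Let $x$ be a charge vector on $[\Lambda]^d$ under the $\ell_1$ or $\ell_2$ metric, and let $c\ge1$. There is a one-pass linear sketch of $n^{O(1/c)}\poly(d,L)$ bits which with high probability returns a value $\widehat\BF$ with
\[\BF(x)\le\widehat\BF\le O(c)\cdot\BF(x).\]
\end{theorem}

To our knowledge, this is the first constant approximation in sublinear space for matching or Steiner forest in high dimension. With $\poly(d,L)$ bits the approximation is $O(\log n/\log\log n)$. The dependence on $c$ is also better than the $n^{\tilde O(1/\sqrt c)}$ obtained for MST in~\cite{CCJLW}. Polynomial space is necessary, and in $\ell_1$ our exponent has the right order.

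\begin{theorem}\label{thm:lb}
Let $p\in\{1,2\}$ and $c\ge1$. A one-pass algorithm that $c$-approximates, with probability $2/3$, the minimum-weight perfect matching of at most $n$ points in $\ell_p$ needs $\Omega(c^{-p}n^{\Omega(1/c^p)})$ bits. This holds without deletions, with $d=O(\log n)$ and $\Lambda=\poly(n)$.
\end{theorem}

The same structural tools answer Question (2).

\begin{theorem}\label{thm:pass}
There is a constant $C$ such that, for all $\eps\in(0,1)$ and $\alpha\ge3$, the MST cost of $n$ points of $[\Lambda]^d$ in $\ell_1$ or $\ell_2$ can be $(1+\eps)$-approximated with high probability by an $\alpha$-pass linear sketch of
\[n^{1-1/\lceil C/(\alpha\eps)\rceil}\cdot\poly(d,\log(n\Lambda),1/\eps)\]
bits. In particular, $O(1/\eps)$ passes suffice with $\poly(d,\log(n\Lambda),1/\eps)$ bits.
\end{theorem}

A short reduction from a theorem of Assadi and N~\cite{AN} shows that this is tight.

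\begin{theorem}\label{thm:passlb}
For fixed $\alpha$ and fixed small $\eps>0$, an $\alpha$-pass $(1+\eps)$-approximation to Euclidean MST in dimension $O(\eps^{-2}\log n)$ needs $n^{1-O(\alpha\eps)}$ bits, even without deletions.
\end{theorem}

Two gaps remain. For matching in $\ell_2$ we only place the exponent between $\Omega(1/c^2)$ and $O(1/c)$, and Theorem~\ref{thm:pass} does not cover two passes. We have not optimized constants or update time.

\paragraph{Other Related Work.}
In low dimension, MST has a one-pass $(1+\eps)$-approximation~\cite{FIS}. Czumaj, Jiang, Krauthgamer and Vesel\'y~\cite{CJKV} approximate planar Steiner forest within a constant, in space polynomial in the number $k$ of color classes. Their $\Omega(k)$ lower bound concerns general color classes and does not apply to pairs. Constant approximations in small polynomial space are known for planar Earth Mover's Distance~\cite{ADIW} and high-dimensional facility location~\cite{CJKVY}. Polynomial lower bounds for large approximation factors were recently proved for the diameter~\cite{KPSW,PSW}. Steiner forest has also been studied with distance queries~\cite{MT}. The question in~\cite{CCJLW} about constructing an approximate MST in constantly many parallel rounds is addressed in~\cite{OS}.

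\subsection{Techniques}

\paragraph{Moats in place of components.}
We split the distance scales into levels using coarse random grids, much as in~\cite{ADIW,CCJLW}. At each level we estimate the dual value grown by the Goemans--Williamson process. That process is not local: a distant point can change which moats are active along an ar\-bi\-trar\-i\-ly long chain. We simulate it inside a ball, with an extra moat that grows inward from the boundary and never stops. Everything this moat has not touched is simulated exactly. If it reaches the center $v$ at time $\sigma$, then by time $2\sigma$ the true moat of $v$ has either retired or reached the boundary. So the simulation loses only a factor of two on the moats that fit in the ball.

\paragraph{Crowds are paid for once.}
As in~\cite{CCJLW}, we inspect the largest ball around $v$ that holds few points. A moat that outgrows this ball is close to a crowd of points, and crowds are so few that we may treat each as a free root. The difficulty is that the resulting error could recur at every level. We show that it does not. The image of an optimal network under successive grids has a length that is a supermartingale, and the part near a crowd is almost entirely destroyed a few levels later. This resembles the packing estimates in Jones's traveling salesman theorem~\cite{Jones}. It makes our losses add instead of multiply, and it removes the polynomial space from the multi-pass algorithm.

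\paragraph{One sparse recovery.}
To sample a point together with its neighborhood, we use locality-sensitive filters with two radii~\cite{BDGL,ALRW}, after mapping to a Hamming cube as in~\cite{KOR}. A single sparse recovery sketch then takes the place of the recursive sampling in~\cite{CCJLW}.

\subsection{Roadmap}
Section~\ref{sec:prelim} sets up the grids, and Section~\ref{sec:structure} proves the structural lemmas. Section~\ref{sec:pass} proves Theorem~\ref{thm:pass}. Section~\ref{sec:local} gives the local estimator, which Section~\ref{sec:sketch} implements in one pass to prove Theorem~\ref{thm:main}. Section~\ref{sec:lb} contains the lower bounds.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Metrics and Networks.}
A Gaussian matrix with $O(\eps^{-2}\log n)$ rows maps $n$ points of $\ell_2$ into $\ell_1$ with distortion $1+\eps$, with high probability. After rounding and scaling, the coordinates are integers of polynomial size. Our algorithms therefore work in $\ell_1$. We write $\|\cdot\|$ for this norm and $\cB(v,r)$ for its closed balls in $\mathbb R^d$.

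A \emph{network} is a finite set $F$ of unit edges of the lattice $\Z^d$. It \emph{serves} a vector $z$ if every component of $(\Z^d,F)$ has total charge zero. Let $\OPT(z)$ be the least size of such a network, and let $\OPT=\OPT(x)$. Routing edges along lattice paths, and shortcutting Euler tours, gives
\[\OPT\le\BF(x)\le2\,\OPT.\]
If $F$ serves $z$ and $F'$ serves $z'$, then $F\cup F'$ serves $z\pm z'$.

\paragraph{Sketching Tools.}
We use two standard linear sketches. The first consists of Reed--Solomon syndromes and a fingerprint, and the second follows from it by subsampling.

\begin{fact}\label{fact:sketch}
Let $z\in\F^U$ have $N$ nonzero entries, where $\F$ is a finite field. With failure probability $\delta$, a linear sketch of $k\cdot\poly\log(|U||\F|/\delta)$ bits returns $z$ if $N\le k$, and reports that $N>k$ otherwise. A linear sketch of $\poly\log(|U||\F|/\delta)$ bits returns a value in $[N,2N]$.
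\end{fact}

We take $\delta$ small enough for a union bound over all uses, and treat these sketches as correct.

\subsection{Random Grids}
Let $c\ge64$ and $b\ge100\,cdL$ be powers of two, fixed later. Set
\[R=b^2,\qquad K=b^8,\qquad h=\lceil\log_b\Lambda\rceil,\]
so that $(h+1)/b\le1/(50c)$. Draw $\omega_0,\omega_1,\dots$ independently and uniformly from $\{0,\dots,b-1\}^d$, and let $f_i(u)=\lfloor(u+\omega_i)/b\rfloor$ coordinatewise. A composition of $j$ consecutive maps has the form $\lfloor(u+\omega)/b^j\rfloor$, with $\omega$ uniform in $\{0,\dots,b^j-1\}^d$.

Put $z_0=x$, and obtain $z_{i+1}$ by moving each charge of $z_i$ from $u$ to $f_i(u)$. This is a linear operation. We call $z_i$ \emph{level} $i$. Its terminals form the set $X_i$, of size $N_i\le n$. The set $X_h$ has diameter at most $d$.

For the analysis, let $F_0$ be an optimal network for $x$, and let $F_{i+1}=f_i(F_i)$. A lattice edge maps to a lattice edge with probability $1/b$, and otherwise to a point, which we discard. The network $F_i$ serves $z_i$, and
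\begin{equation}\label{eq:basic}
\E\big[b^i|F_i|\big]\le\OPT,\qquad N_i\le2|F_i|.
\end{equation}
We omit the subscript $i$ when the level is fixed.

\section{Moats and Crowds}\label{sec:structure}

\subsection{The Moat-Growing Process}
Fix a level. At time $t\ge0$, each terminal $v$ has a radius $r_v(t)$, starting from zero. A pair $u,v$ is \emph{tight} if $r_u+r_v\ge\|u-v\|$. The \emph{clusters} are the components of the graph of tight pairs. A cluster is \emph{active} if its total charge is nonzero. Radii grow at rate one in active clusters and are constant in the others. The \emph{moat} of a cluster $S$ is $\bigcup_{v\in S}\cB(v,r_v)$.

Whenever clusters merge, we join them by a tree of newly tight pairs. These edges form the \emph{merge forest}, in which every cluster spans a subtree.

Initially each terminal is the \emph{leader} of its cluster. If a merged cluster is active, the lexicographically first of its leaders remains and the others retire. If it is inactive, all retire. An active cluster is formed from at least one active part, so it has exactly one leader. Let $\tau(v)$ be the minimum of $R$ and the time at which $v$ retires.

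A \emph{state} is a pair $(S,t)$, where $t<R$ and $S$ is active at time $t$. The \emph{mass} of a set of states is the integral over $t$ of the number of its states at time $t$. The total mass is
\[D=\sum_{v\in X}\tau(v).\]
Nothing merges before time $1/2$, so $N/2\le D\le nR$. The length of a merge edge created by time $R$ is the mass of the states that contain exactly one of its endpoints.

The next lemma is the analysis of~\cite{AKR,GW}, in the form we need.

\begin{lemma}\label{lem:gw}
\emph{(a)} If a set of states has all its moats inside $\Omega\subseteq\mathbb R^d$, then its mass is at most the length of $F\cap\Omega$. In particular, $D\le|F|$.

\emph{(b)} There are a vector $z'$ with at most $D/R$ nonzero entries and a network $H$ serving $z-z'$ with $|H|\le2D$. If no cluster is active at time $R$, then $z'=0$.
\end{lemma}

\begin{proof}
(a) Distinct clusters have disjoint moats. If $S$ is active, some component of $F$ has points both inside and outside its moat, since otherwise $S$ would have charge zero. The length of $F$ inside the moat therefore grows at rate at least one. Each point of $F$ enters the union of the moats only once, and the claim follows.

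(b) For each cluster active at time $R$, let $z'$ place the charge of that cluster on its leader. These leaders have $\tau=R$, so there are at most $D/R$ of them. Every tree of the merge forest at time $R$ is now balanced for $z-z'$, and carries a unique flow with these supplies. Keep only the edges with nonzero flow.

Fix $t<R$ and contract the clusters of time $t$, which leaves a forest. An inactive cluster contains none of the final leaders, so its charge under $z-z'$ is zero. By flow conservation, its degree is not one. Hence the degrees of the active clusters sum to at most twice their number. Integrating over $t$ bounds the length of the kept edges by $2D$. Let $H$ route them along lattice paths.
\end{proof}

Together, the levels account for the whole optimum.

\begin{lemma}\label{lem:levels}
With probability at least $0.99$, we have $\sum_{i=0}^hb^iD_i\ge\OPT/300$.
\end{lemma}

\begin{proof}
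Let $H_i,z_i'$ come from Lemma~\ref{lem:gw}(b). The union of $f_i(H_i)$ and an optimal network for $z_{i+1}$ serves the image of $z_i'$ under $f_i$. Dilate this union by $u\mapsto bu-\omega_i$, and join each point in the support of $z_i'$ to the corner of its grid cell, using at most $db\le R$ edges per point. The result serves $z_i'$. Adding $H_i$ gives
\[\OPT(z_i)\le3D_i+b|f_i(H_i)|+b\,\OPT(z_{i+1}).\]
At level $h$, a leader surviving to time $R\ge d$ would have absorbed all terminals, whose total charge is zero. So no cluster is active at that time, and $\OPT(z_h)\le2D_h$. Therefore
\[\OPT\le3\sum_{i\le h}b^iD_i+\sum_{i<h}b^{i+1}|f_i(H_i)|.\]
Let $U$ be the last sum, restricted to those $i$ with $\sum_{j\le i}b^jD_j\le\OPT/300$. This condition and $H_i$ are determined before $\omega_i$ is drawn, so $\E U\le2\,\OPT/300$. If the conclusion fails, then $U\ge0.99\,\OPT>0$. By Markov's inequality this has probability below $0.01$.
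\end{proof}

\subsection{A Structural Lemma}
For a terminal $v$, let $\kappa(v)$ be the least $r$ such that $\cB(v,r)$ contains more than $K$ terminals. It is a positive integer or $\infty$, and $\kappa(u)\le\kappa(v)+\|u-v\|$. Call $v$ \emph{crowded} if $\kappa(v)\le b^4$.

Scan the crowded terminals in increasing order of $\kappa$. Make $v$ a \emph{root} if $\cB(v,\kappa(v))$ shares no terminal with the corresponding ball of an earlier root. The set $Z$ of roots satisfies
\begin{equation}\label{eq:roots}
|Z|\le N/K,\qquad \dist(v,Z)\le2\kappa(v)\ \text{ for every crowded }v.
\end{equation}
Let $W$ be the number of edges of $F$ that lie in $\cB(v,b^5)$ for some root $v$. Lemma~\ref{lem:gw}(a) and \eqref{eq:roots} show that
\begin{equation}\label{eq:near}
\text{the states whose moats lie within $b^4$ of a crowded terminal have mass at most }W.
\end{equation}
Each $b^iW_i$ can be as large as $\OPT$. The key fact is that their sum is of the same order.

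\begin{lemma}\label{lem:crowd}
$\sum_{i=0}^h\E[b^iW_i]\le8\,\OPT$.
\end{lemma}

\begin{proof}
Condition on $\omega_0,\dots,\omega_{i-1}$, and apply the next seven grid maps. An edge of $F_i$ not counted by $W_i$ survives with probability $b^{-7}$.

The ball of radius $b^5$ around a root lies in a box of side $2b^5$. Each coordinate of the box is split by the grid independently with probability $\theta=2b^{-2}$. If $k$ coordinates are split, the image lies in a $k$-dimensional unit cube, which has $k2^{k-1}$ edges. The expected number is $d\theta(1+\theta)^{d-1}\le2d\theta$. Using $|Z_i|\le2|F_i|/K$, we get
\[b^7\,\E|F_{i+7}|\le|F_i|-W_i+4db^5|Z_i|\le|F_i|-W_i+|F_i|/b.\]
Multiply by $b^i$, take expectations, and sum over $i\le h$. The sum telescopes, and \eqref{eq:basic} bounds what remains by $7\,\OPT+(h+1)\OPT/b$.
\end{proof}

\section{An $\alpha$-Pass Linear Sketch for MST}\label{sec:pass}

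We prove Theorem~\ref{thm:pass} with error $O(\eps)$; rescaling $\eps$ then gives the stated form. Assume that $c=1/\eps$ is a power of two and at least $64$. Take the least admissible $b$, which is $\poly(d,\log(n\Lambda),1/\eps)$.

Let $P_i$ be the image of the input set $P$ at level $i$. The algorithm sketches the vector that counts the points in each cell, modulo a prime larger than $n$. Its support is $P_i$. The analysis uses the MST charges from the introduction, so $\OPT\le\MST(P)$. A level with $|P_i|=1$ is detected by Fact~\ref{fact:sketch} and contributes zero to all the sums below. At the other levels $X_i=P_i$, and every cluster except $P_i$ itself is active.

\subsection{The Estimator}
A \emph{$t$-component} is a component of the graph joining points at distance at most $t$. Let $C_i(t)$ be the number of $t$-components of $P_i$, minus one. By Kruskal's algorithm, $\MST(P)=\int_0^\infty C_0(t)\,dt$.

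After rescaling by $b^i$, distances at level $i$ differ from the original ones by at most $db^i$. Hence
\[C_0(b^i(t+d))\le C_i(t)\le C_0(b^i(t-d))\qquad\text{for }t\ge d.\]
Let $I_0=\{0,\dots,R-1\}$, and $I_i=\{b,\dots,R-1\}$ for $i\ge1$. The rescaled ranges tile $[0,b^{h+2})$, and $d/b\le\eps/100$. So
\begin{equation}\label{eq:kruskal}
\sum_{i=0}^hb^i\sum_{t\in I_i}C_i(t)=(1\pm\eps)\,\MST(P).
\end{equation}

For a $t$-component $S$ with $t<R$, define
\[\ell(S)=\MST(S),\qquad a(S)=\min\Big\{b^3,\ \min_{u\in S}\kappa(u)-1\Big\}.\]
If $\ell(S)\le b^3$, then $|S|\le K$, and therefore $a(S)\ge t$. Call $S$ \emph{short} if $\ell(S)\le\min\{b^3,a(S)/\eps\}$, and \emph{long} otherwise. Our estimator counts only the short components.

\begin{lemma}\label{lem:long}
At each level, the number of long $t$-components, summed over integers $t<R$, is at most $3|F|/b+8\eps W$.
\end{lemma}

\begin{proof}
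For each $t$, the lengths $\ell(S)$ sum to at most $\MST(X)\le2|F|$. Components with $\ell(S)>b^3$ thus contribute at most $2R|F|/b^3=2|F|/b$.

Any other long component $S$ has $1\le a(S)<\eps\ell(S)\le b^3$. It contains a point $u_S$ with $\kappa(u_S)=a(S)+1\le2\eps\ell(S)$. This point is crowded, so $\dist(u_S,Z)\le4\eps\ell(S)$. Let $\mathcal M$ consist of the inclusion-minimal components of this kind, over all thresholds. Components form a laminar family, so the members of $\mathcal M$ are disjoint.

Every long component of this kind contains $u_S$ for some $S\in\mathcal M$. The $t$-component of $u_S$ contains a root once $t\ge4\eps\ell(S)$, and at most $|Z|$ components contain a root. These components therefore contribute at most
\[R|Z|+4\eps\sum_{S\in\mathcal M}\ell(S).\]
The clusters at time $t/2$ are the $t$-components. By Kruskal's formula, $\ell(S)$ is at most twice the mass of the states whose clusters are proper subsets of $S$. Their moats lie within $b^3+R\le b^4$ of $u_S$. So \eqref{eq:near} gives $\sum_{S\in\mathcal M}\ell(S)\le2W$. Finally, $R|Z|\le|F|/b$.
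\end{proof}

\subsection{Implementing the Estimator}

\begin{lemma}\label{lem:count}
Let $j=\lceil10/(\alpha\eps)\rceil$. For a given level and integer $t<R$, an $\alpha$-pass linear sketch of $n^{1-1/j}\poly(b)$ bits counts the short $t$-components to within $N/b^3$, with probability $1-O(b^{-4})$.
\end{lemma}

\begin{proof}
Let $s=\max\{1,\lfloor(\alpha-2)/2\rfloor\}\ge\alpha/5$. For a short component $S$, fix an MST of $S$ by lexicographic tie-breaking. Its \emph{seeds} are a maximal set of points, chosen greedily in lexicographic order, whose distances along this tree exceed $s\,a(S)$. An Euler tour shows that there is either one seed or fewer than $2/(s\eps)$. So there are at most $j$.

In the first pass, sample the points $2j$-wise independently at a rate $\theta$, and recover the sample. We need either $\theta=1$ or $\theta^jN\ge b^{10}$, together with $\theta N\le n^{1-1/j}\poly(b)$. We try every power of two for $\theta$ and select one using the estimate of $N$. With an extra factor $b^4$ in the sparsity, recovery succeeds with probability $1-b^{-4}$.

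Each sampled point maintains an explored set, initially just itself. In each later pass, we recover for every explored point the largest ball around it that has radius at most $b^3$ and contains at most $K$ points. The explored set then becomes the $t$-component of the sampled point among the recovered points. It is abandoned if it exceeds $K$ points.

Consider a tree path in a short component $S$. Its edges have length at most $t\le a(S)$. One pass reaches every vertex within path distance $a(S)$ of the last explored vertex, and a second pass reaches at least one more vertex. Thus the $\alpha-2$ passes following the first explore everything within tree distance $s\,a(S)$ of a sampled point.

If all seeds of $S$ were sampled, all of $S$ has now been explored. The last pass recovers a ball of radius at least $t$ around each of its points. This certifies that $S$ is a $t$-component, and reveals $a(S)$, $\ell(S)$ and the seeds. So we can list exactly the short components whose seeds were all sampled.

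Give such a component weight $\theta^{-k}$ if it has $k$ seeds. The total weight is unbiased. Its terms are pairwise independent, so its variance is zero if $\theta=1$ and at most $N\theta^{-j}\le N^2b^{-10}$ otherwise. Chebyshev's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pass}]
In \eqref{eq:kruskal}, replace each $C_i(t)$ by the estimate of Lemma~\ref{lem:count}, minus one. There are at most $b^3$ estimates, so all are accurate with probability $1-O(1/b)$. By Lemma~\ref{lem:long} and \eqref{eq:basic}, the additional error is then at most
\[\sum_{i\le h}b^i\big(5|F_i|/b+8\eps W_i\big).\]
By Lemma~\ref{lem:crowd}, this has expectation $O(\eps)\OPT$. Apply Markov's inequality, and take the median of $O(\log n)$ parallel copies.
\end{proof}

\section{A Local Estimator for Balanced Forests}\label{sec:local}

We return to general charges and fix a level. Our goal is to approximate $D$ by a sum of quantities that can be computed from balls containing few terminals.

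\subsection{Growing Moats Inside a Ball}
Fix a terminal $v$ and $a>0$. The \emph{local process} runs on the terminals in $\cB(v,a)$ and one extra terminal $*$, whose distance to $u$ is $a-\|u-v\|$. The cluster of $*$ is always active. All other rules are unchanged. Let $\sigma_a(v)$ be the time at which $v$ joins the cluster of $*$.

In the true process, the \emph{reach} of $v$ is the maximum of $\|u-v\|+r_u$ over its cluster.

\begin{lemma}\label{lem:front}
Let $\sigma=\sigma_a(v)$.

\emph{(a)} Before time $\sigma$, the cluster of $v$ has the same history in both processes, and its moat lies in $\cB(v,a)$. In particular, $\min\{\tau(v),\sigma\}$ is determined by the charges in $\cB(v,a)$.

\emph{(b)} If $\tau(v)\ge2\sigma$, then the reach of $v$ at time $2\sigma$ is at least $a$.
\end{lemma}

\begin{proof}
Write $\hat r_u$ for the local radii, and $t_u$ for the time at which $u$ joins the cluster of $*$. We claim that $\hat r_u(t)\ge r_u(t)$ always, with equality for $t\le t_u$. We use induction over the merge times of the two processes.

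Suppose the claim holds at time $t$, and let $S$ be a local cluster not containing $*$. The radii agree on $S$, so $S$ is connected in the true process. Suppose $u\in S$ and $u'\notin S$ are tight in the true process. If $u'\in\cB(v,a)$, the pair is also tight locally. Otherwise $\|u-u'\|\ge a-\|u-v\|$ and $r_{u'}(t)\le t=\hat r_*(t)$, so $u$ and $*$ are tight locally. Both cases are impossible, so $S$ is a true cluster.

Until the next merge, $S$ therefore grows at the same rate in both processes, while the cluster of $*$ grows at full rate. This proves the claim. Part (a) follows, since a terminal $u$ that is not tight with $*$ has $\|u-v\|+r_u<a$.

For (b), follow a locally tight path from $v$ toward $*$ at time $\sigma$, until it meets $*$ or a terminal that joined earlier. Repeat from there, at that terminal's joining time. This gives a sequence $v=u_0,\dots,u_k=*$ with joining times $\sigma=t_0\ge\dots\ge t_k=0$, in which $u_j,u_{j+1}$ are locally tight at time $t_j$. With the convention $r_*(0)=0$, the claim gives
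\[\dist(u_j,u_{j+1})\le r_{u_j}(t_j)+r_{u_{j+1}}(t_{j+1})+(t_j-t_{j+1}).\]
We show by induction that, for $j<k$, the terminal $u_j$ is in the true cluster of $v$ at time $2\sigma-t_j$. This is clear for $j=0$. If it holds for $j$, then, since this cluster is active until time $2\sigma$,
\[r_{u_j}(2\sigma-t_{j+1})\ge r_{u_j}(t_j)+(t_j-t_{j+1}).\]
For $j+1<k$, the pair $u_j,u_{j+1}$ is therefore tight at time $2\sigma-t_{j+1}\ge t_{j+1}$. For $j+1=k$, we obtain $r_{u_j}(2\sigma)\ge a-\|u_j-v\|$, as required.
\end{proof}

\subsection{The Estimator}
Let $\mathcal A$ be the set of powers of two in $[1/(2c),R]$. For $a\in\mathcal A$, define
\[\xi_a(v)=\max_{a'\in\mathcal A,\ a'\le a}\min\{\tau(v),\sigma_{a'}(v)\}.\]
This is nondecreasing in $a$, and is determined by the charges in $\cB(v,a)$. Let $a(v)$ be the largest $a\in\mathcal A$ with $ca<\kappa(v)$. It exists because $\kappa(v)\ge1$. The slack $c$ is what a single pass will cost us, and we compensate for it only near crowds. Set $w(v)=c$ if $\kappa(v)\le2cR$, and $w(v)=1$ otherwise. The estimator is
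\[\Psi=\sum_{v\in X}w(v)\,\xi_{a(v)}(v).\]

\begin{lemma}\label{lem:est}
We have $D\le36\Psi$. Moreover, $\sum_v\xi_R(v)\le D$ and $\sum_{v\text{ crowded}}\xi_R(v)\le W$.
\end{lemma}

\begin{proof}
Before time $\xi_R(v)$, the terminal $v$ leads an active cluster whose moat lies in $\cB(v,R)$. With \eqref{eq:near}, this gives the last two inequalities.

Let $\lambda(v)$ be the first time at which the reach of $v$ is at least $a(v)$. A state $(S,t)$ with leader $v$ is \emph{early} if $t<\lambda(v)$, and \emph{late} otherwise. Give it weight $w(v)$. By Lemma~\ref{lem:front}(b),
\[\min\{\tau(v),\lambda(v)\}\le2\,\xi_{a(v)}(v).\]
So the early states have weighted mass at most $2\Psi$. It remains to bound the late states.

Call $v$ \emph{overgrown} if $\lambda(v)<\tau(v)$, and let $S_v$ be its cluster at time $\lambda(v)$. Call an overgrown $v$ \emph{minimal} if no overgrown $u\in S_v$ has $\lambda(u)<\lambda(v)$. Clusters are laminar and have at most one leader, which yields three facts:
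\begin{itemize}
\item The sets $S_v$ of minimal terminals are disjoint.
\item Every late state contains a minimal terminal.
\item If $v$ is minimal, every state inside $S_v$ before time $\lambda(v)$ is early.
\end{itemize}

The states containing a root have mass at most $R|Z|\le D/2$. The states containing $v$ but no root have mass at most $\rho(v):=\min\{R,\dist(v,Z)\}$, because $r_v$ grows during each of them. Hence the late states have mass at most $D/2+\sum_{v\text{ minimal}}\rho(v)$.

Fix a minimal $v$. At time $\lambda(v)$, some $u\in S_v$ has $\|u-v\|+r_u\ge a(v)$. Choose such a $u$ so that no earlier terminal on the merge-forest path from $v$ to $u$ has this property. Merge edges have length at most $2R$, so the path stays within $3R$ of $v$.

The length of the path plus $r_u$ is at least $a(v)$. A state before time $\lambda(v)$ contributes to this sum only if its cluster meets the path. It then contributes at rate at most two, since it meets the path in a subpath. So such states have mass at least $a(v)/2$. They lie inside $S_v$ and are early, so their leaders are within $R$ of the path, and within $4R$ of $v$.

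If $a(v)=R$, then $\rho(v)\le a(v)$. Otherwise $\kappa(v)\le2c\,a(v)\le cR$. In that case $v$ is crowded and $\rho(v)\le4c\,a(v)$. Also, all these leaders have $\kappa\le cR+4R\le2cR$, and so have weight $c$. In both cases, $\rho(v)$ is at most $8$ times the weighted mass of the early states inside $S_v$. Summing over the disjoint sets $S_v$ gives $D\le2\Psi+D/2+16\Psi$.
\end{proof}

\section{A Single-Pass Sketching Algorithm}\label{sec:sketch}

\subsection{Summing Local Functions}
The following lemma applies to any vector $z$ over a finite field whose elements have $\poly(b)$ bits.

\begin{lemma}\label{lem:sample}
Let $a\in[1/(2c),2cR]$ be a power of two. Let $g(v)\in[0,R]$ be computed by a fixed rule from $v$ and the restriction of $z$ to $\cB(v,a)$. A linear sketch of $n^{O(1/c)}\poly(b)$ bits returns, with probability $1-b^{-3}$, a value $G$ with
\[\sum_{v\in X:\ \kappa(v)>ca}g(v)-\frac N{b^3}\ \le\ G\ \le\sum_{v\in X:\ \kappa(v)>a}g(v)+\frac N{b^3}.\]
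\end{lemma}

\begin{proof}
Assume $N\ge1$, since $N=0$ can be detected. Put $\eta=b^{-6}$. Let $m$ be the least multiple of $20c$ that is at least both $50\ln n$ and $c\log_2((K+1)/\eta)$.

\emph{Hashing.} Define $\phi:\Z^d\to\{0,1\}^m$ with independent coordinates. Each coordinate takes a randomly shifted grid of side $\max\{1,ca\}$ and hashes its cells to pairwise independent uniform bits. Points at distance at most $a$ differ in a coordinate with probability at most $1/(2c)$. Points at distance more than $ca$ differ with probability at least $(1-1/e)/2$. Writing $d_H$ for Hamming distance, Chernoff bounds give
\begin{align}
\Pr[d_H(\phi(u),\phi(v))>3m/c]&\le2^{-3m/c}\le\eta/(K+1)&&\text{if }\|u-v\|\le a,\label{eq:close}\\
\Pr[d_H(\phi(u),\phi(v))\le m/5]&\le e^{-m/50}\le1/n&&\text{if }\|u-v\|>ca.\label{eq:far}
\end{align}

The \emph{core} and \emph{halo} of $y\in\{0,1\}^m$ are the Hamming balls around $y$ of radii $m/20$ and $m/20+3m/c\le m/10$. Let $V_0$ and $V_1$ be their sizes. Increasing a radius of at least $m/20$ by one multiplies the size by at most $21$. So $V_1/V_0\le21^{3m/c}=n^{O(1/c)}\poly(b)$.

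\emph{The sketch.} Choose a pairwise independent set of centers $\cC\subseteq\{0,1\}^m$ of density $\theta$, where $1/4\le\theta V_0N\le1$. As before, we try all powers of two and select $\theta$ using the estimate of $N$. Restrict $z$ to the points $u$ for which $\phi(u)$ lies in the halo of some center. Apply sparse recovery to this restriction, with sparsity $k=\lceil(K+1+V_1/V_0)/\eta\rceil$.

If there are more than $k$ nonzero entries, output zero. Otherwise, for each recovered terminal $v$, let $\tilde g(v)$ be the value of the rule on the recovered vector. Set $\tilde g(v)=0$ instead if more than $K$ recovered terminals lie in $\cB(v,a)$. Let $J_v$ be the number of centers whose core contains $\phi(v)$, and output
\[G_0=\frac1{\theta V_0}\sum_vJ_v\,\tilde g(v).\]

\emph{Expectation.} Take $\tilde g(v)=0$ when $v$ is not recovered. The expected contribution of a terminal $v$ is the mean of $\tilde g(v)$ in the following experiment. Draw $\phi$, draw $y$ uniformly from the core of $\phi(v)$, and draw $\cC$ conditioned on $y\in\cC$.

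Fix $K+1$ terminals of $\cB(v,a)$, or all of them if there are fewer. By \eqref{eq:close}, they all map into the halo of $y$ with probability at least $1-\eta$. When this happens and recovery succeeds, $\tilde g(v)$ equals $g(v)$ if $\kappa(v)>a$, and is zero otherwise.

Now suppose $\kappa(v)>ca$. The halo of $y$ lies within $m/5$ of $\phi(v)$. By \eqref{eq:far}, it receives at most $K+1$ terminals in expectation. By pairwise independence, the other halos receive at most $N\theta V_1\le V_1/V_0$ in expectation. So recovery succeeds with probability at least $1-\eta$. It follows that $\E G_0$ lies between the two sums in the statement, up to an error of $2\eta RN=2N/b^4$.

\emph{Variance.} When recovery succeeds, at most $k$ terminals have $J_v\ne0$. Also, $\E J_v^2\le2\theta V_0$. By Cauchy--Schwarz,
\[\E G_0^2\le\frac{R^2k}{(\theta V_0)^2}\sum_{v\in X}\E J_v^2\le8kR^2N^2.\]
The average of $k\cdot\poly(b)$ independent copies therefore has the required accuracy.
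\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We may assume that $c$ is a power of two, with $64\le c=O(\log n)$. Let $b$ be the least admissible power of two with $b\ge n^{1/c}$.

\paragraph{Compressing the Charges.}
Replace each charge $\gamma\in\F_q^M$ by $\sum_j\gamma_j\zeta^j$. Here $\zeta$ is uniform in an extension of $\F_q$ with at least $M(nb)^{10}$ elements. This map is linear, and kills a fixed nonzero charge with probability at most $(nb)^{-10}$.

The supports $X_i$ and the values $\xi_a(v)$ depend only on which of $O(n^2b^2)$ charges are zero. These are the charges of single cells and of the clusters in the exact local processes. With probability $1-O(1/b)$, compression thus changes none of these quantities.

For MST, we also maintain the total compressed charge and recover one point of $P$ by subsampling. By linearity, the balancing update can be applied to that point after the stream ends.

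\paragraph{One Level.}
For each $a\in\mathcal A$, apply Lemma~\ref{lem:sample} with radius $a$ and $g=\xi_a-\xi_{a/2}$, where $\xi_{1/(4c)}=0$. Let $G'$ be the sum of the results. Apply it once more with radius $2cR$ and $g=\xi_R$, obtaining $G''$. Ignoring the additive errors,
\[\sum_v\xi_{a(v)}(v)\le G'\le\sum_v\xi_R(v),\qquad
\sum_{\kappa(v)>2c^2R}\xi_R(v)\le G''\le\sum_{\kappa(v)>2cR}\xi_R(v).\]
Let $Y=cG'-(c-1)G''$. Terminals with $\kappa(v)>2cR$ have $a(v)=R$, so $Y\ge\Psi$. Terminals with $\kappa(v)\le2c^2R$ are crowded, so Lemma~\ref{lem:est} gives $Y\le D+cW$.

There are at most $b$ calls to Lemma~\ref{lem:sample} per level. Their errors change $Y$ by at most $N/b\le D/100$. With probability $1-O(1/b)$, every level therefore satisfies
\[D_i/60\le Y_i\le2D_i+cW_i.\]

\paragraph{All Levels.}
Let $\widehat Y=\sum_{i\le h}b^iY_i$. By Lemma~\ref{lem:levels}, $\widehat Y\ge\OPT/18000$ with probability at least $0.99-O(1/b)$. If $\OPT=0$, then $\widehat Y=0$, so assume $\OPT>0$ for the upper bound.

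Recall that $D_i\le\min\{|F_i|,nR\}$. The levels with $b^i\le\OPT/(nR)$ add at most $2\,\OPT$ to $\sum_ib^iD_i$. By \eqref{eq:basic}, with probability $0.99$ the network $F_i$ is empty at the first level with $b^i\ge100\,\OPT$, and hence at all later levels. At most $\log_b(100nR)+1\le c+4$ levels remain, and each adds at most $\OPT$ in expectation.

By Lemma~\ref{lem:crowd}, $c\sum_ib^iW_i$ has expectation at most $8c\,\OPT$. Markov's inequality now gives $\OPT/18000\le\widehat Y\le O(c)\,\OPT$ with probability at least $0.9$. We output $36000$ times the median of $O(\log n)$ copies. The total space is $n^{O(1/c)}\poly(b)=n^{O(1/c)}\poly(d,L)$. \qed

\section{Lower Bounds}\label{sec:lb}

\subsection{Matching in One Pass}
Inserting a point twice has no effect on the matching cost, so insertions act as updates modulo two. Following an idea of Hosseini, Lovett and Yaroslavtsev~\cite{HLY}, we precede the real input by several random sets and condition on the memory states. We then show that a small random background hides almost every point from the algorithm.

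\begin{proof}[Proof of Theorem~\ref{thm:lb}]
For an integer $k\ge2$, set
\[\delta=(3200c)^{-p},\qquad d=\lceil100\log_2k\rceil,\qquad m=\lceil\delta k\rceil,\qquad T=\lceil\log_2(200k)\rceil.\]
We prove a bound of $\Omega(\delta k^{\delta/2})$, and may assume $\delta k\ge1$. Let $U=\{0,1\}^d$, with uniform measure $\mu$. Identify subsets of $U$ with vectors in $\F_2^U$.

\emph{The stream.} Draw $k$ independent pairs $(u_j,v_j)$, with $u_j$ uniform. In the \textsc{near} case, $v_j$ is obtained by flipping each bit of $u_j$ with probability $\delta$. In the \textsc{far} case, it is uniform and independent. Let $B$ be the set formed by $m$ uniform samples from $U$, and let $\beta$ be a uniform subset of $B$.

Insert independent uniform subsets $A_1,\dots,A_T$ of $U$, followed by
\[A_{T+1}=A_1+\dots+A_T+\beta+\sum_j(e_{u_j}+e_{v_j}).\]
Finally, insert the origin if the number of insertions is odd. There are at most $n=(T+1)2^d+1=\poly(k)$ points. To make them distinct, scale the cube by $n^2$ and append the number of the phase as a coordinate. This has a negligible effect on the costs, so we ignore it.

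By the triangle inequality, the matching cost is that of the points of odd multiplicity. In the \textsc{near} case its expectation is at most $k(\delta d)^{1/p}+(m+1)d^{1/p}\le4k(\delta d)^{1/p}$. With probability $0.99$ it is therefore at most $kd^{1/p}/(8c)$. In the \textsc{far} case, with probability $0.99$ the sampled points and the origin are pairwise at Hamming distance at least $d/4$. The cost is then at least $kd^{1/p}/4$.

A $c$-approximation thus distinguishes the two cases with advantage at least $0.3$. Fix its coins so that this remains true. Let $s$ be its memory size, including one bit for the parity of the number of insertions.

\emph{Few points are exposed.} Let $\Pi$ list the memory states after $A_1,\dots,A_T$. Given $\Pi$, these sets are independent. Also $I(A_i;\Pi)\le s$, because $A_i$ is independent of the earlier states and affects the later ones only through the $i$-th.

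Fix $\Pi$ and $B$, and let $\nu_i$ be the conditional law of $A_i|_{U\setminus B}$. For $u\notin B$, let $\gamma_i(u)$ be the total variation distance between $\nu_i$ and its translate by $e_u$. For $u\in B$, let $\gamma_i(u)=0$. Define
\[\Phi_i(B)=I\big(A_i|_B\,;\,\Pi\ \big|\ A_i|_{U\setminus B}\big)\le s.\]
For $u\notin B$, the chain rule gives
\[\Phi_i(B\cup\{u\})-\Phi_i(B)=1-H\big(A_i(u)\ \big|\ A_i|_{U\setminus(B\cup\{u\})},\Pi\big).\]
This increment is nonincreasing in $B$. Its expectation over $B$ and a uniform $u$ is therefore at most $s/m$.

Let $\pi$ be the conditional probability that $A_i(u)=1$, given $\Pi$ and the other coordinates outside $B$. Then $\gamma_i(u)$ is the mean of $|2\pi-1|$ given $\Pi$. Pinsker's and Jensen's inequalities yield $\E\,\gamma_i(u)^2\le2s/m$.

Call $u$ \emph{exposed} if $\prod_i\gamma_i(u)>2^{-T}$, and let $Q$ be the set of exposed points. By the AM--GM inequality, an exposed point has $\frac1T\sum_i\gamma_i(u)^2>1/4$. So $\E\,\mu(Q)\le8s/m$, and $\mu(Q)\le800s/m$ with probability $0.99$.

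\emph{Only exposed points matter.} The output is a function of $\Pi$ and $A_{T+1}$. Given $\Pi$ and $B$, the set $A_{T+1}$ is uniform on $B$. Independently, outside $B$ it is the sum of the pairs and a draw from $\nu=\nu_1*\dots*\nu_T$.

Let $\partial$ be the signed measure with mass $1/2$ at $0$ and $-1/2$ at $e_u$. Then $\partial*\partial=\partial$, so
\[\|\nu*\partial\|_1\le\prod_i\|\nu_i*\partial\|_1=\prod_i\gamma_i(u).\]
In either case, erasing all unexposed points among the $u_j,v_j$ thus changes the law of $A_{T+1}$ by at most $2k2^{-T}\le0.01$.

The pairs are independent of $Q$. By hypercontractivity on the cube~\cite[Chapter 9]{OD}, a \textsc{near} pair lies in $Q\times Q$ with probability at most $\mu(Q)^{1/(1-\delta)}\le\mu(Q)^{1+\delta}$. A \textsc{far} pair does so with probability $\mu(Q)^2$. Both kinds have uniform marginals. After erasure, their laws are therefore within total variation distance $4\mu(Q)^{1+\delta}$. Summing over the pairs,
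\[0.3\le0.03+4k(800s/m)^{1+\delta}.\]
Hence $s=\Omega(mk^{-1/(1+\delta)})=\Omega(\delta k^{\delta/2})$, and the theorem follows from $k=n^{\Omega(1)}$.
\end{proof}

\subsection{MST in Several Passes}
We use the lower bound for noisy gap cycle counting.

\begin{fact}[Assadi and N~\cite{AN}]
Fix $k\ge3$ and $\alpha$. A graph on $6tk$ vertices consists of $4t$ disjoint paths on $k$ vertices, together with either $2t$ cycles of length $k$ or $t$ cycles of length $2k$. Distinguishing the two cases with probability $2/3$, in $\alpha$ passes over the edges, requires $t^{1-O(\alpha/k)}$ bits.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:passlb}]
Take $k=\lfloor1/(100\eps)\rfloor$, and replace each edge $uv$ by the point $e_u+e_v$. Both cases give the same number $n\le6tk$ of points. Their Euclidean distances are $\sqrt2$ for adjacent edges and $2$ otherwise.

If the graph has $j$ components, the MST costs $\sqrt2(n-j)+2(j-1)$. Since $j$ is either $6t$ or $5t$, the two costs differ by a factor of at least $1+1/(21k)\ge1+4\eps$. A Johnson--Lindenstrauss map with a polylogarithmic seed reduces the dimension to $O(\eps^{-2}\log n)$ with distortion $1+\eps$. A $(1+\eps)$-approximation then still separates the two cases.
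\end{proof}

\end{document}
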